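\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newcommand{\sA}{\mathscr A}\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}\newcommand{\sG}{\mathscr G}
\newcommand{\sH}{\mathscr H}\newcommand{\sO}{\mathscr O}
\newcommand{\sT}{\mathscr T}
\newcommand{\bB}{\mathbb B}\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hol}{Hol}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
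\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{obs}[thm]{Observation}
\numberwithin{equation}{section}

\title{Log canonical Kähler pairs with trivial first Chern class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Greb, Kebekus and Peternell split the tangent sheaf of a projective variety
with canonical singularities and numerically trivial canonical class into
strongly stable foliations. For log canonical singularities such a splitting
need not exist. We prove a filtered form of their theorem for all compact
Kähler log canonical pairs with vanishing first Chern class and arbitrary
rational coefficients. After a finite crepant cover, the tangent sheaf of the
pair is filtered by the relative tangent sheaves of a tower of meromorphic
fibrations. The graded pieces are trivial or strongly stable, and the
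restricted holonomy group of their sum is a product of special linear and
symplectic groups. The proof uses neither Ricci-flat metrics nor algebraic
approximation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Introduction and main result}

The structure theory of singular varieties with trivial canonical class starts
from an infinitesimal form of the Beauville--Bogomolov decomposition.

\begin{thm}[{Greb--Kebekus--Peternell, \cite[Thm.~1.3]{GKP}}]\label{thm:GKP}
A projective variety with canonical singularities and numerically trivial
canonical class has a quasi-étale cover $A\times Z$, where $A$ is Abelian, $Z$
has augmented irregularity zero, and $\sT_Z$ is a direct sum of strongly stable
foliations with trivial determinants.
\end{thm}

For klt singularities much more is now known. The summands have holonomy $\SL$
or $\Sp$ \cite{GGK}, they have algebraic leaves, and they come from a product
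decomposition \cite{Dru,HP}. The Kähler case was reduced to the projective one
by algebraic approximation \cite{BGL}. For klt pairs one can split off a
rationally connected factor carrying the boundary \cite{MW,MWWZ}; those theorems
do not decompose this factor further.

For log canonical singularities the product decomposition is false, and the
tangent sheaf need not be polystable \cite{BFPT,CG}. Guenancia \cite{Gue} has
proposed to describe Kähler pairs with reduced boundary by means of irreducible
ones, fibrations and finite covers. He determines the logarithmic forms on log
smooth pairs with stable logarithmic tangent bundle in dimension at most nine,
and shows that polystability can fail even if the complement of the boundary is
simply connected.

We describe the tangent sheaf for all log canonical Kähler pairs. The space need
not be algebraic, and the boundary need not be reduced.

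\subsubsection*{Main result}

A \emph{Calabi--Yau pair} is a log canonical pair $(X,\Delta)$, where $X$ is a
connected normal compact Kähler space, $\Delta$ is an effective $\bQ$-divisor,
possibly zero, and $c_1(K_X+\Delta)=0$ in $H^2(X,\bR)$. The coefficients $1$ and
$1-\frac1m$ are called \emph{standard}. A finite cover is \emph{admissible} if,
in codimension one, it ramifies only over components with a coefficient
$1-\frac1m$, with index dividing $m$. With the crepant boundary, such a cover is
again a Calabi--Yau pair. If $\Delta$ is reduced, admissible means quasi-étale.

The \emph{tangent sheaf} $T$ of the pair is $\sT_X(-\log\Delta)$ if $\Delta$ is
reduced. In general it is an equivariant sheaf on a Galois cover, see
Section~\ref{ssec:T}. A saturated subsheaf $\sF\subseteq\sT_X$ determines a
saturated subsheaf $F\subseteq T$. We write $K_\sF=\det\sF^*$, and $\Delta_\sF$
for the part of $\Delta$ to which $\sF$ is not tangent. The \emph{holonomy group}
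of a polystable sheaf of degree zero is the group of automorphisms of a general
fibre that fix all global tensors, cf.~\cite{BK}. Its identity component is the
\emph{restricted holonomy group}.

\begin{thm}[Filtration of the tangent sheaf]\label{thm:main}
Let $(X,\Delta)$ be a Calabi--Yau pair. After replacing it by an admissible
cover, there is a tower of meromorphic fibrations
$$
X=Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_k=\{\mathrm{pt}\}
$$
with the following properties. Let $\sF_j$ be the foliation induced by
$X\dashrightarrow Y_j$. Set $E_j=(F_j/F_{j-1})^{**}$, $r_j=\operatorname{rank}E_j$
and $\Delta_j=\Delta_{\sF_j}-\Delta_{\sF_{j-1}}$.
\begin{enumerate}
\item We have $K_{\sF_j}+\Delta_{\sF_j}\sim_\bQ0$ for all $j$.
\item For each $j$, one of the following holds.
\begin{enumerate}
\item[(a)] The divisor $\Delta_j$ is reduced, and $E_j\cong\sO_X^{\oplus r_j}$.
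\item[(b)] The divisor $\Delta_j$ is reduced, and $E_j$ is a sheaf on $X$ with
holonomy group $\SL(r_j)$ or $\Sp(r_j)$, where $r_j\ge2$.
\item[(c)] The divisor $\Delta_j$ has a non-standard coefficient, the restricted
holonomy group of $E_j$ is $\SL(r_j)$ or trivial, and the general fibre of
$Y_{j-1}\dashrightarrow Y_j$ is rationally connected.
\end{enumerate}
In cases {\rm(b)} and {\rm(c)}, the equivariant sheaf $E_j$ is strongly stable:
it is stable for every Kähler class on every admissible cover.
\item The restricted holonomy group of $\bigoplus E_j$ is the product of those
of the $E_j$.
\end{enumerate}
\end{thm}

If $\Delta=0$, the cover is quasi-étale, all $\sF_j$ have trivial determinant,
and case (c) does not occur. If $X$ is moreover projective and canonical, the
filtration splits by \cite[Cor.~6.12]{GKP}, and we recover the decomposition of
the tangent sheaf in Theorem~\ref{thm:GKP}. In general the filtration does not
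split, and the theorem fails for singularities worse than log canonical; see
Section~\ref{sec:limits}.

\subsubsection*{Other results}

There is also a canonical tower, for which no cover is needed. Recall that the
socle of a semistable sheaf is its largest polystable subsheaf of the same
slope. Taking socles of successive quotients gives the socle filtration.

\begin{cor}[The canonical tower]\label{cor:socle}
The socle filtration of the tangent sheaf of a Calabi--Yau pair $(X,\Delta)$ does
not depend on the Kähler class. Each of its terms is induced by a meromorphic
fibration of $X$.
\end{cor}

\subsubsection*{Outline of the paper}

Sections~\ref{sec:forms} and \ref{sec:ss} treat forms with unitary monodromy and
the semistability of $T$. In Section~\ref{sec:crit} we show that every saturated
subsheaf of degree zero is the kernel of a closed logarithmic form with finite
monodromy. The idea of studying the determinants of such subsheaves, and of
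choosing a cover with the largest number of factors, comes from \cite{GKP}.
Section~\ref{sec:hol} proves a non-pseudoeffectivity statement. As in
\cite{Dru,HP}, it is combined with an algebraicity criterion, here that of Ou
\cite{Ou}.

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, with a different
argument for each of the three cases. A non-standard coefficient gives a
pseudo-reflection of order at least three that normalises the holonomy group.
Trivial pieces are integrated by Hartogs extension, which avoids minimal models
of the Kähler manifolds $Y_j$. For the remaining pieces, any holonomy group other
than $\SL$ or $\Sp$ would yield a connection whose geodesics are affine lines,
and a logarithmic volume form rules these out.

\subsubsection*{Global conventions}

We write $n=\dim X$. Degrees are taken with respect to a Kähler form $\omega$ on
$X$ and its pull-backs. A Zariski-open set is \emph{big} if its complement has
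codimension at least two. Quotients, tensor products and pull-backs of sheaves
are replaced by their reflexive hulls. A \emph{cover} is a finite surjection of
connected normal spaces. A \emph{fibration} is a dominant meromorphic map with
irreducible general fibre. Its base may be taken to be a compact Kähler manifold.

\section{Differential forms on pairs}\label{sec:forms}

\subsection{The tangent sheaf of a pair}\label{ssec:T}

For a prime divisor $Q\subset X$, let $1-a(Q)$ be its coefficient in $\Delta$. At
a general point of $Q$ we use coordinates $x,y_2,\dots,y_n$ with $Q=\{x=0\}$. A
Galois cover $\gamma:X'\to X$, with group $\Gamma$, is \emph{adapted} if
$\gamma^*\Delta$ is integral. Following \cite{CP}, let $T\subseteq\gamma^*\sT_X$
be the reflexive subsheaf generated over these points by
$$
x^{1-a(Q)}\partial_x,\ \partial_{y_2},\dots,\partial_{y_n}.
$$
Its formation commutes with enlarging $X'$ and with admissible covers of $X$.

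The assignment $\sF\mapsto F=T\cap\gamma^*\sF$ identifies saturated subsheaves of
$\sT_X$ with $\Gamma$-invariant saturated subsheaves of $T$. If $\sF$ is tangent
to $Q$, then $F=\gamma^*\sF$ there. Otherwise $F$ has a local frame
\begin{equation}\label{eq:frame}
x^{1-a(Q)}\xi_1,\ \xi_2,\dots,\xi_r,
\end{equation}
where the $\xi_i$ form a frame of $\sF$ and $\xi_2,\dots,\xi_r$ are tangent to
$Q$. Hence $\det F^*=\gamma^*(K_\sF+\Delta_\sF)$. These frames also show the
following.

\begin{obs}[Inertia]\label{obs:inertia}
Let $\sF\subset\sF'$ be saturated, $E=F'/F$ and
$\Delta_E=\Delta_{\sF'}-\Delta_\sF$. Consider a generator of the inertia group at
a general point over $Q$. If $Q$ is a component of $\Delta_E$ with $0<a(Q)<1$, it
acts on the fibre of $E$ as a pseudo-reflection whose order is the denominator of
$a(Q)$. Otherwise it acts trivially. In particular, if $\Delta_E$ is reduced,
then $E$ descends to a reflexive sheaf on $X$, which we again call $E$.
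\end{obs}

\subsection{Twisted forms}

A \emph{twisted form} is a multivalued holomorphic form on a dense Zariski-open
set, whose monodromy is a unitary character, and which has the following shape at
the general point of every prime divisor $Q$ on every bimeromorphic model: it is
$x^c$ times a meromorphic form, with $c\in\bQ$. Writing
$\alpha=\frac{dx}x\wedge\alpha'+\alpha''$, where $\alpha',\alpha''$ do not involve
$dx$, we set
$$
\ell_Q(\alpha)=\min\{\ord_Q\alpha',\ord_Q\alpha''\},\qquad
o_Q(\alpha)=\min\{\ord_Q\alpha'-a(Q),\ord_Q\alpha''\}.
$$
The second number is defined for divisors on a pair. It is the vanishing order of
$\alpha$ as a section of $\bigwedge^qT^*$.

We call $\alpha$ \emph{logarithmic} if $\ell_Q(\alpha)\ge0$ for all $Q$ on all
models. It suffices to check this on one smooth model on which $\alpha$ is
holomorphic outside an snc divisor. The property is preserved and detected by
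pull-back under dominant meromorphic maps of compact spaces. On a compact Kähler
space, logarithmic forms with finite monodromy are closed, by \cite{Del} applied
to a resolution of a cyclic cover.

\begin{lem}[Absence of affine lines]\label{lem:noA1}
Let $\eta\ne0$ be a logarithmic twisted form of top degree on a compact manifold
$Y$, holomorphic on a Zariski-open set $U$. Let $\bB$ be a ball. If a generically
submersive meromorphic map $\bB\times\bP^1\dashrightarrow Y$ sends $\bB\times\bC$
holomorphically to $U$, then it is constant on each $\{b\}\times\bC$.
\end{lem}

\begin{proof}
The pull-back of $\eta$ is single-valued and holomorphic on $\bB\times\bC$, with
at most a logarithmic pole along $t=\infty$. Its contraction with $\partial_t$ is
$O(1/t)$, hence zero. So the differential of the map kills $\partial_t$.
\end{proof}

\subsection{An extension result}

We use the criterion of Kebekus and Schnell \cite[Thm.~1.1]{KS}. A holomorphic
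form $\alpha$ on the smooth locus of a normal complex space extends to a
resolution if, locally, the top forms $\alpha\wedge\beta$ and
$d\alpha\wedge\beta'$ extend for all Kähler differentials $\beta,\beta'$ of
complementary degree.

\begin{lem}[Extension and residues]\label{lem:ext}
Let $(W,\Delta_W)$ be a $\bQ$-factorial dlt pair, and let $\alpha$ be a twisted
form with finite monodromy on an open subset. Assume that along each prime
divisor $Q$ of this subset,
\begin{equation}\label{eq:star}
\text{$\alpha$ is single-valued and holomorphic, or }\ \ell_Q(\alpha)\ge a(Q).
\end{equation}
Then $\alpha$ is logarithmic. If $S$ is a component of $\lfloor\Delta_W\rfloor$
with $\ell_S(\alpha)=0$, then the residue $\alpha_S$ satisfies
$o_P(\alpha_S)\ge0$ for all prime divisors $P\subset S$, with respect to the
different $\Delta_S$.
\end{lem}

Note that \eqref{eq:star} holds whenever $o_Q(\alpha)=0$, because the orders of
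$\alpha'$ and $\alpha''$ are congruent modulo $\mathbb Z$.

\begin{proof}
The question is local. Let $g$ be an equation of a multiple of
$\lfloor\Delta_W\rfloor$, and let $\epsilon>0$ be small and rational. The pair
$(W,\Delta_\epsilon=\Delta_W-\epsilon\dv g)$ is klt. The form
$\alpha_\epsilon=g^\epsilon\alpha$ satisfies \eqref{eq:star} for this pair, and so
does $d\alpha_\epsilon$.

Let $W'$ be the cyclic cover defined by the monodromy of $\alpha_\epsilon$. The
form $\alpha_\epsilon$ is holomorphic on the smooth locus of $W'$. The cover
ramifies only over divisors where the second alternative of \eqref{eq:star}
holds, and wedging with a Kähler differential of $W'$ does not decrease
$\ell_Q$. Thus $\alpha_\epsilon\wedge\beta$ and $d\alpha_\epsilon\wedge\beta'$ are
bounded multiples of a local multivalued generator of $K_W+\Delta_\epsilon$. They
are locally $L^2$ and extend to a resolution. By the criterion, so does
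$\alpha_\epsilon$. Hence $\ell_Q(\alpha)\ge-\epsilon\ord_Qg$ for every divisor $Q$
over $W$. Letting $\epsilon\to0$ gives the first claim.

The residue of a logarithmic form is logarithmic. If we write
$\alpha_S=\frac{dy}y\wedge\alpha'+\alpha''$ along $P=\{y=0\}$, this gives
$\ord_P\alpha''\ge0$. For every Kähler differential $\beta$ on $W$ of
complementary degree, $\alpha\wedge\beta$ is a bounded multiple of a generator of
$K_W+\Delta_W$. So $\alpha_S\wedge\beta|_S$ is a bounded multiple of a generator
of $K_S+\Delta_S$. This gives $\ord_P\alpha'\ge a(P)$.
\end{proof}

\subsection{A criterion for finite monodromy}

The use of cohomology jump loci in the next lemma follows \cite{CKP}; see
\cite{Wan} for Kähler versions of that method.

\begin{lem}[Finite monodromy]\label{lem:jump}
Let $B$ be an snc divisor on a compact Kähler manifold $N$. Let $\Sigma$ be the
set of unitary characters of $\pi_1(N\setminus B)$ with prescribed local
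monodromies of finite order. Suppose that only finitely many $\chi\in\Sigma$ are
the monodromy of a non-zero logarithmic $q$-form that is holomorphic on
$N\setminus B$. Then these characters have finite order.
\end{lem}

\begin{proof}
The forms in question are the sections of $\Omega^q_N(\log B)\otimes L_\chi$, where
$L_\chi$ is the Deligne extension, with residues in $[0,1)$, of the corresponding
local system $\bC_\chi$. By \cite{Tim},
$$
h^q(N\setminus B,\bC_\chi)=\sum_{i+j=q}h^j\bigl(N,\Omega^i_N(\log B)\otimes L_\chi\bigr).
$$
The summands are upper semicontinuous on $\Sigma$. If $\chi$ is one of our
characters, the summand with $j=0$ drops at all nearby points. So $\chi$ is an
isolated point of the intersection of $\Sigma$ with a jump locus of $h^q$. Jump
loci are finite unions of torsion translates of subtori \cite{BW}, and $\Sigma$ is
a torsion translate of a closed subgroup. An isolated point of the intersection
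is therefore torsion.
\end{proof}

\begin{cor}[Existence of adapted covers]\label{cor:adapted}
A Calabi--Yau pair satisfies $K_X+\Delta\sim_\bQ0$ and has an adapted cover.
\end{cor}

\begin{proof}
On a log resolution, let $B$ be the union of the exceptional divisors and the
strict transform of $\Delta$. The pull-back of $K_X+\Delta$ is unitary flat. This
gives a twisted $n$-form $\Omega$ with $\ell_Q(\Omega)=a(Q)$ for all $Q\subset X$.
It is logarithmic because the pair is log canonical. Any logarithmic $n$-form
$\Omega'$, holomorphic outside $B$ and with the same local monodromies, has
$\ell_Q(\Omega')\ge a(Q)$. So $|\Omega'/\Omega|$ is plurisubharmonic on $X$, hence
constant. By Lemma~\ref{lem:jump}, $\Omega$ has finite monodromy. The associated
cyclic cover is adapted.
\end{proof}

\section{Semistability of the tangent sheaf}\label{sec:ss}

A real $(n-1,n-1)$-class on a compact Kähler manifold is \emph{movable} if it is
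non-negative on all pseudoeffective classes. Slopes with respect to such a class
have the usual properties: maximal destabilising subsheaves exist, and
$\mu_{\max}$ and $\mu_{\min}$ are additive under tensor products; see
\cite{Ou,CaP}.

\begin{thm}[{Algebraicity criteria, Ou \cite{Ou}, see also \cite{CaP}}]\label{thm:Ou}
Let $\sH$ be a foliation on a compact Kähler manifold.
\begin{enumerate}
\item If $\mu_{\min}(\sH)>0$ for some movable class, then $\sH$ is induced by a
fibration with rationally connected general fibre.
\item If $\sH$ is not induced by a fibration, then $\sH^*$ is pseudoeffective.
That is, on a smooth model of the space of lines in $\sH$, the bundle $\sO(1)$
becomes pseudoeffective after adding a divisor that lies over a set of
codimension at least two. \qed
\end{enumerate}
\end{thm}

The next proposition is due to Campana and Păun \cite{CP} in the projective
case. We adapt their proof.

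\begin{prop}[Pseudoeffectivity]\label{prop:psef}
Let $(X,\Delta)$ be a Calabi--Yau pair and $\pi:\wt X\to X$ a log resolution. Let
$\wt\Delta$ be the sum of the strict transform of $\Delta$ and the reduced
exceptional divisor. Then $K_\sF+\wt\Delta_\sF$ is pseudoeffective for every
saturated $\sF\subseteq\sT_{\wt X}$. In particular, the tangent sheaf of
$(X,\Delta)$ is semistable of degree zero.
\end{prop}

\begin{proof}
\emph{Step 1: A destabilising foliation.} Let $\wt T$ be the tangent sheaf of
$(\wt X,\wt\Delta)$, on the adapted cover induced by one of $X$. We compute slopes
on a resolution of that cover, with respect to the pull-back of a movable class
on $\wt X$. It suffices to show that $\mu_{\max}(\wt T)\le0$ for every such class.

Suppose that the maximal destabilising subsheaf $F$ has positive slope. It is
Galois invariant, so it comes from some $\sF\subseteq\sT_{\wt X}$. The frames
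\eqref{eq:frame} show that the Lie bracket defines a morphism
$\bigwedge^2F\to\wt T/F$. It vanishes for slope reasons, so $\sF$ is a foliation.
Since $F\subseteq\gamma^*\sF$ has full rank, $\mu_{\min}(\sF)>0$. Hence $\sF$ is
induced by a fibration with rationally connected fibres. We show that
$K_\sF+\wt\Delta_\sF$ is pseudoeffective, which contradicts $\mu(F)>0$.

\emph{Step 2: Positivity.} Take a log resolution $\sigma:X_1\to\wt X$ on which the
fibration is a morphism $f:X_1\to Y$. Let $\Delta_1$ be the horizontal part of the
sum of $\sigma^{-1}_*\wt\Delta$ and the reduced exceptional divisor. Since
$K_{\wt X}+\wt\Delta$ is $\bQ$-effective, so is $K_{X_1}+\Delta_1$ on a general
fibre. All holomorphic two-forms on $X_1$ come from $Y$, and this implies that
$f$ is projective \cite{CH}. Choose a Hermitian line bundle $A$ and a Kähler form
$\omega_Y$ such that the curvature of $A$ plus $f^*\omega_Y$ is positive.

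For rational $0<\delta\ll\epsilon$, put $L=(1-\delta)\Delta_1+\epsilon A$, with its
natural klt weight $\varphi_L$. Then $K_{X_1/Y}+L$ is big on a general fibre. For
$m$ sufficiently divisible, consider the weight
$$
\varphi(x)=\sup\Bigl\{\tfrac2m\log|s(x)| \;:\;
s\in H^0\bigl(X_y,m(K_{X_y}+L)\bigr),\ \int_{X_y}|s|^{2/m}e^{-\varphi_L}\le1\Bigr\},
$$
where $X_y$ is the fibre through $x$. By the plurisubharmonic variation of Bergman
kernels \cite{BP,PT}, applied locally on $Y$, we have
$dd^c\varphi\ge-\epsilon f^*\omega_Y$ over a dense Zariski-open subset of $Y$.

Consider a point of $\wt X$ at which $\sF$ is regular and $\sigma$ is an
isomorphism. The mean value inequality on the local leaves bounds $\varphi$ from
above near that point, in a frame of $K_\sF+L$. Such points form a big open set,
so the weight extends, and
$K_\sF+(1-\delta)\wt\Delta_\sF+\epsilon\,\sigma_*(A+f^*\omega_Y)$ is
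pseudoeffective. Now let $\epsilon\to0$.
\end{proof}

\section{Subsheaves of degree zero}\label{sec:crit}

From now on $(X,\Delta)$ is a Calabi--Yau pair.

\begin{defn}[Critical subsheaves, steps]
A saturated subsheaf $\sF\subseteq\sT_X$ is \emph{critical} if $F$ has degree
zero. A \emph{step} is an inclusion $\sF\subsetneq\sF'$ of critical subsheaves. We
also refer to it by its quotient $E=F'/F$. It is \emph{stable} if no critical
subsheaf lies strictly in between.
\end{defn}

The stable steps are the Jordan--Hölder factors of the $\Gamma$-sheaf $T$. They are
polystable on $X'$, because the socle is $\Gamma$-invariant.

\subsection{Integrability}

\begin{prop}[The form of a critical subsheaf]\label{prop:form}
Every critical subsheaf $\sF$ is the kernel of a decomposable logarithmic form
$\eta_\sF$ with finite monodromy, such that $o_Q(\eta_\sF)=0$ for all prime
divisors $Q\subset X$. Consequently $\sF$ is a foliation,
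$K_\sF+\Delta_\sF\sim_\bQ0$, and $\sF$ is critical for every Kähler class.
\end{prop}

\begin{proof}
The consequences hold because $\eta_\sF$ is closed and a power of it trivialises a
multiple of $K_X+\Delta-K_\sF-\Delta_\sF$.

\emph{Step 1: A twisted form.} Let $\mu:(W,\Delta_W)\to(X,\Delta)$ be a projective
crepant $\bQ$-factorial dlt modification whose exceptional divisors all have
coefficient one. It exists by the minimal model program for projective morphisms
of analytic spaces \cite{DHP,Fuj}. Let $\wt X$ be a log resolution of $(X,\Delta)$
that dominates $W$, and transport $\sF$ to these models.

By Proposition~\ref{prop:psef}, the class of $K_\sF+\wt\Delta_\sF$ contains a closed
positive current. The current has zero mass against $\pi^*\omega^{n-1}$, so it is
an effective $\pi$-exceptional divisor $\wt\Lambda$. Its coefficients are rational,
because the classes of the exceptional divisors are linearly independent. We also
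have $K_{\wt X}+\wt\Delta\sim_\bQ Z$, with $Z$ exceptional over $W$. A $\bQ$-line
bundle with zero Chern class is unitary flat. So $\sF$ is the kernel of a
decomposable twisted form $\eta$ with $\sum o_Q(\eta)Q=Z-\wt\Lambda$ on $\wt X$. On
$W$ we obtain
$$
\textstyle\sum o_Q(\eta)\,Q=-\Lambda,\qquad\text{with $\Lambda$ effective and $\mu$-exceptional.}
$$
A power of the monodromy of $\eta$ is a character of $\pi_1(\wt X)$. Since $W$ has
rational singularities, the fibres of $\wt X\to W$ have finite first homology. The
monodromy of $\eta$ is therefore finite locally on $W$.

\emph{Step 2: The form is logarithmic.} By Lemma~\ref{lem:ext} it suffices to show
that $\Lambda=0$. Let $S$ be a component of $\Lambda$. Then $(S,\Delta_S)$ is a
Calabi--Yau pair. Locally put $\alpha=g\eta$, where $g$ is a multivalued equation of
$\Lambda$. All orders $o_Q(\alpha)$ vanish, so Lemma~\ref{lem:ext} applies.

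Let $\beta$ be the residue of $\alpha$ along $S$ if this is non-zero. Otherwise let
$\beta=\alpha|_S$. In the second case $\beta\neq0$, and up to a constant it is the
residue of $\frac{dh}h\wedge\alpha$, for an equation $h$ of a multiple of $S$. In
both cases $\beta$ is decomposable, and $o_P(\beta)\ge0$ for all prime divisors
$P\subset S$. The local forms $\beta$ define a form with values in a $\bQ$-line
bundle numerically equivalent to $\Lambda|_S$. If $\sG\subseteq\sT_S$ is its kernel,
then for every Kähler class on $S$,
$$
\deg\Lambda|_S=\deg\bigl(K_\sG+(\Delta_S)_\sG\bigr)+\textstyle\sum_Po_P(\beta)\deg P\ \ge\ 0
$$
by Proposition~\ref{prop:psef}. Summing over $S$ gives
$\Lambda^2\cdot\omega_W^{n-2}\ge0$ for all Kähler classes $\omega_W$ on $W$.

Suppose that $\Lambda\ne0$, and let $d\le n-2$ be the dimension of its image in $X$.
Take $\omega_W=\mu^*\omega+\epsilon H$, with $H$ relatively ample. The term of lowest
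order in $\epsilon$ is a positive multiple of
$\Lambda^2\cdot\mu^*\omega^d\cdot H^{n-2-d}$. This number is negative, by the negative
definiteness of exceptional curves on a surface slice. This is a contradiction.

\emph{Step 3: The monodromy is finite.} Let $q$ be the degree of $\eta$. Let
$B\subset\wt X$ consist of $\lfloor\wt\Delta\rfloor$ and the components of
$\wt\Delta$ to which $\sF$ is tangent. Then $\eta$ is holomorphic outside $B$. Let
$\eta'\neq0$ be any logarithmic $q$-form, holomorphic outside $B$, with the same
local monodromies. Along a fractional component $Q\subset B$, the number
$\ell_Q(\eta')$ is non-negative and congruent to $a(Q)$, hence at least $a(Q)$. So
$o_Q(\eta')\ge0$ for all $Q\subset X$.

Thus $\eta'$ embeds a unitary flat line bundle on $X'_{\mathrm{reg}}$ into
$\bigwedge^qT^*$. This sheaf is semistable of degree zero, so the line bundle is one
of its finitely many Jordan--Hölder factors. By the maximum principle the line
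bundle determines its unitary monodromy. So only finitely many characters occur,
and Lemma~\ref{lem:jump} applies.
\end{proof}

\subsection{The base of a critical fibration}

\begin{lem}[Descent to the base]\label{lem:base}
Let $\sF$ be critical and induced by a fibration $f:X\dashrightarrow Y$. For a
suitable model $Y$, the map $f$ restricts to an equidimensional surjection
$X^\circ\to Y^\circ$ from a big smooth open set onto a Zariski-open set, and the
following holds.
\begin{enumerate}
\item We have $\eta_\sF=f^*\eta$ for a logarithmic top form $\eta$ on $Y$ with finite
monodromy. On $Y^\circ$ its divisor is $-B$, where $B$ has smooth support and
coefficients in $[0,1]$. The sheaf $T/F$ is the pull-back of the tangent sheaf of
$(Y^\circ,B)$.
\item Let $\sF\subset\sF'$ be a step with $\Delta_E$ reduced and $\det E\cong\sO_X$.
After removing a set of codimension two from $X^\circ$, we have $E=f^*\sE$ for an
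involutive subbundle $\sE\subseteq\sT_{Y^\circ}(-\log\lceil B\rceil)$. The
trivialisation of $\det E$ descends to $\det\sE$.
\end{enumerate}
\end{lem}

\begin{proof}
By flattening, we choose $Y$ so that every prime divisor of $X$ dominates $Y$ or a
divisor of $Y$. Removing a set of codimension two from $X$ gives $X^\circ$. The form
$\eta_\sF$ is closed and killed by $\sF$, so it equals $f^*\eta$.

Suppose that $Q$ dominates a divisor $P\subset Y$ with multiplicity $e$. At a general
point of $Q$, the map is $(x,y_2,\dots,y_n)\mapsto(x^e,y_2,\dots,y_q)$. With
$a(P):=\ell_P(\eta)$, the equation $o_Q(\eta_\sF)=0$ reads $e\cdot a(P)=a(Q)$. Hence
$a(P)\in[0,1]$. If $y_1$ is the equation of $P$, then $y_1^{a(P)}dy_1/y_1$ pulls back
to $e\,x^{a(Q)}dx/x$. Along a horizontal divisor, coordinates on $Y$ pull back to
some of the $y_i$. This proves (1).

The foliation $\sF'$ contains $\sF$, so it is the preimage of a foliation $\sH$ on
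$Y$. The closed form $\eta_{\sF'}$ descends as well. The ratio
$\theta=\eta_\sF/\eta_{\sF'}$ is a multivalued generator of $\det E^*$ with finite
monodromy, hence a constant multiple of the trivialisation. It is therefore
single-valued, and it descends to $Y$. If $\sH$ is not tangent to a divisor $P$ of
$Y^\circ$, then $\theta$ has order $a(P)-1$ along $P$ as a section of $K_\sH$. So
$a(P)\in\{0,1\}$. Thus $\sH$ is tangent to all fractional components of $B$, and
$\sE=\sH\cap\sT_{Y^\circ}(-\log\lceil B\rceil)$ has the required properties.
\end{proof}

\section{Holonomy and pseudoeffectivity}\label{sec:hol}

\subsection{The Bochner principle}

In this subsection and the next, $X$ may be any normal compact Kähler space. Let $E$
be a polystable reflexive sheaf of degree zero, locally free on a big smooth open
set $X^\circ$. Let $\psi\le-1$ be smooth on $X^\circ$, with analytic singularities
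along $X\setminus X^\circ$. By the Donaldson--Uhlenbeck--Yau theorem for normal
Kähler spaces \cite{Che,CGN}, $E|_{X^\circ}$ has a Hermitian metric $h$ whose
curvature satisfies $R\wedge\omega^{n-1}=0$. The metric is \emph{moderate}: local
sections of $E$ and $E^*$ satisfy $\log|s|_h\le-C\psi$. Tensor products of polystable
sheaves are polystable \cite{Che}, and so are pull-backs to covers.

\begin{lem}[Liouville property]\label{lem:liou}
Let $p:M\to X^\circ$ be a proper holomorphic map from a manifold. Let $\Xi$ be a closed
positive form of bidimension $(1,1)$ on $M$, such that $p_*\Xi$ is a constant multiple
of $\omega^{n-1}$. If $w$ is locally quasi-plurisubharmonic, $0\le w\le-C\psi\circ p$
and $dd^cw\wedge\Xi\ge0$, then $dw\wedge d^cw\wedge\Xi=0$.
\end{lem}

\begin{proof}
On a log resolution, $\psi$ is locally $\sum c_i\log|z_i|^2$ plus a smooth function.
The divisors $\{z_i=0\}$ are exceptional. So the non-negative form
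$\sqrt{-1}\,dz_i\wedge d\bar z_i\wedge\omega^{n-1}$ vanishes along $\{z_i=0\}$, and is
$O(|z_i|^2)$. Hence $d\psi\wedge d^c\psi\wedge\omega^{n-1}$ is bounded on the
resolution. For a smooth function $\rho$ that is $0$ on $(-\infty,0]$ and $1$ on
$[1,\infty)$, put $\rho_k=\rho(\psi+k)$. Integration by parts and the Cauchy--Schwarz
inequality give
$$
\int\rho_k^2\,dw\wedge d^cw\wedge\Xi\le4\int w^2\,d\rho_k\wedge d^c\rho_k\wedge\Xi
=O(k^2e^{-\delta k})
$$
for some $\delta>0$. Let $k\to\infty$.
\end{proof}

Apply the lemma to $w=\log(1+|s|^2)$, where $s$ is a global tensor of $E$ or of its
pull-back to a cover. We find that $|s|$ is constant, so $s$ is parallel by Bochner's
formula. Conversely, parallel tensors are holomorphic and extend by reflexivity. A
reductive group is determined by its invariant tensors, and we obtain the following.

\begin{cor}[Bochner principle]\label{cor:bochner}
The group $G=\Hol(E)$ is the Zariski closure of the holonomy group of $h$, and
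$E|_{X^\circ}$ has a holomorphic $G$-structure. Summands of tensor constructions on
$E$, and morphisms between them, correspond to subrepresentations and $G$-equivariant
maps. The identity component of $G$ does not change under covers, and $G$ becomes
connected on a quasi-étale cover. \qed
\end{cor}

\subsection{Highest weight vectors}

Suppose now that $E$ is stable, $\det E\cong\sO_X$, and $G$ is connected. Then $G$ is
semisimple and acts irreducibly on the fibre $V$. It has a unique closed orbit in the
space of lines of $V$. Let $M\to X^\circ$ be the associated bundle, and
$\widehat M\subset E|_{X^\circ}$ the set of non-zero vectors on these lines. If $G$ is
$\SL(V)$ or $\Sp(V)$, then $\widehat M$ consists of all non-zero vectors.

A \emph{gauge} is a plurisubharmonic function $u\not\equiv-\infty$ on $\widehat M$ with
$u(tv)=u(v)+\log|t|$ and $u\le\log|\cdot|_h-C\psi$. If a meromorphic extension of
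$\sO_M(1)$ to a compact model of $M$ is pseudoeffective, then a gauge exists, because
$h$ is moderate. The next result is a variant of the theorem of Höring and Peternell
\cite[Thm.~1.1]{HP}; compare also the analytic approach of \cite{CCP}.

\begin{prop}[Gauges force flatness]\label{prop:gauge}
If a gauge exists, then $h$ is flat.
\end{prop}

\begin{proof}
Parallel transport preserves $M$. The form $\Theta=dd^c\log|\cdot|_h$ on $M$ therefore
splits as $\Theta_V+\Theta_H$. Here $\Theta_V$ is vertical and positive on the fibres,
and at $[v]$ the horizontal form $\Theta_H$ is a fixed non-zero multiple of
$\langle Rv,v\rangle/|v|^2$. In particular $\Theta_H\wedge\omega^{n-1}=0$. If $d$ is
the dimension of the fibres, then
$$
\Xi=\Theta^d\wedge\omega^{n-1}=\Theta_V^d\wedge\omega^{n-1}
$$
is closed and positive, and $\Theta\wedge\Xi=0$.

Let $\varphi=u-\log|\cdot|_h$ and $w=\log(1+e^\varphi)$. From $dd^c\varphi\ge-\Theta$ we
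get $dd^cw\ge-\frac{e^\varphi}{1+e^\varphi}\Theta$, and so $dd^cw\wedge\Xi\ge0$. By
Lemma~\ref{lem:liou} the horizontal derivatives of $w$ vanish. Expand $w$ in
eigenfunctions of the Laplacian of the fibres. Each component is a weakly parallel,
hence parallel, section of a bundle of finite rank. The closure of the holonomy group
of $h$ is a maximal compact subgroup of $G$, and acts transitively on the closed orbit.
So $w$ and $\varphi$ are constant.

It follows that $\Theta\ge0$. As $\Theta_H$ has trace zero, $\Theta_H=0$. For every
tangent vector $\xi$, the Hermitian form $\langle R(\xi,\bar\xi)v,v\rangle$ thus
vanishes on an irreducible complex cone that spans $V$. By polarisation, $R=0$.
\end{proof}

\subsection{Unitary local systems}

We return to Calabi--Yau pairs. The first step of the next proof is a variant of
Kashiwara's quasi-unipotence theorem \cite{Kas}.

\begin{prop}[Unitary monodromy]\label{prop:unitary}
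Every unitary representation of $\pi_1(X_{\mathrm{reg}})$ of finite rank has virtually
Abelian image.
\end{prop}

\begin{proof}
\emph{Step 1: Local monodromies have finite order.} Resolve $X$ by blow-ups over its
singular locus, obtaining $\pi:\wt X\to X$ with snc exceptional divisor $\bigcup S_i$.
There is a divisor $A=\sum a_iS_i$ with all $a_i>0$ and $-A$ relatively ample. For small
$\epsilon>0$ the class $\wt\omega=\pi^*\omega-\epsilon A$ is Kähler, and
$A\cdot S_i\cdot\wt\omega^{n-2}<0$ for all $i$, as one sees from the term of lowest order
in $\epsilon$. The symmetric matrix $m_{ij}=S_i\cdot S_j\cdot\wt\omega^{n-2}$ has
non-negative entries off the diagonal. It is therefore negative definite.

Let $\nu:U(1)\to\bR$ be any homomorphism of abstract groups. Apply $\nu$ to the
eigenvalues of the monodromy around $S_i$, to get a Hermitian operator $L_i$. Put
$n_i=(\tr L_i^2)^{1/2}$. The meridian of $S_i$ is central in the fundamental group of a
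tubular neighbourhood of $S_i$ minus $\bigcup S_j$. So each of its eigenspaces
$V_\lambda$ is a local system there, and $\nu\circ\det V_\lambda$ is a real cohomology
class of degree one. By the Gysin sequence, its residue divisor has class zero on $S_i$.
Multiply this relation by $\nu(\lambda)$, sum over $\lambda$, and intersect with
$\wt\omega^{n-2}$. This gives
$$
m_{ii}n_i^2+\sum_{j\ne i}\ \sum_{C\subseteq S_i\cap S_j}\tr(L_iL_j)_C\;C\cdot\wt\omega^{n-2}=0,
$$
where $C$ runs through the components, and the trace is formed with the commuting
monodromies near $C$. Since $\tr(L_iL_j)_C\le n_in_j$, we get $\sum m_{ij}n_in_j\ge0$. So
all $n_i$ vanish. As $\nu$ was arbitrary, all eigenvalues are roots of unity.

\emph{Step 2: Conclusion.} By Selberg's lemma we may pass to a quasi-étale cover and
assume that the image is torsion-free. By Step~1 on that cover, the representation
factors through $\pi_1(\wt X)$. By semistability, every line bundle
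$L\subseteq\Omega^q_{\wt X}$ has $L\cdot\pi^*\omega^{n-1}\le0$, and hence $\kappa(L)\le0$.
So $\wt X$ has no Bogomolov sheaves, that is, it is special. Linear representations of
the fundamental group of a special compact Kähler manifold have virtually Abelian image,
by \cite[Thm.~7.8]{Cam}; see also \cite{CCE}.
\end{proof}

\begin{cor}[Non-existence of gauges]\label{cor:nogauge}
On a Calabi--Yau pair, a stable sheaf of rank at least two with trivial determinant and
connected holonomy group has no gauge.
\end{cor}

\begin{proof}
Otherwise it is unitary flat on a big open set, by Proposition~\ref{prop:gauge}. Its
monodromy is Zariski dense in a non-trivial connected semisimple group, contradicting
Proposition~\ref{prop:unitary}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Choice of the cover}

\begin{lem}[Preparation]\label{lem:cover}
After an admissible cover, the following holds.
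\begin{enumerate}
\item Every stable step remains stable on all admissible covers.
\item For every stable step $E$, either $\Delta_E$ has a non-standard coefficient, or
$\Delta_E$ is reduced and $\det E\cong\sO_X$.
\item The direct sum of the Jordan--Hölder factors of the second kind has connected
holonomy group on $X$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an admissible cover on which the Jordan--Hölder length, which is at most $n$, is
maximal. This gives (1), and (1) persists on further admissible covers. By
Observation~\ref{obs:inertia}, the fractional part of $\Delta_E$ depends only on the
$\Gamma$-sheaf $E$. So for (2) it suffices to consider one Jordan--Hölder series.

Let $\sF\subset\sF'$ be a step of this series such that $\Delta_E$ has standard
coefficients. The monodromy of $\eta_\sF/\eta_{\sF'}$ is finite. It has order $m$ around
the components of $\Delta_E$ with coefficient $1-\frac1m$, and is trivial around all other
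divisors. The corresponding cyclic cover is admissible. On it, $\Delta_E$ is reduced and
$\det E$ is trivial. Doing this for each such step gives (2). A further quasi-étale cover
gives (3), by Corollary~\ref{cor:bochner}.
\end{proof}

We assume these properties for the rest of Section~\ref{sec:proof}. We also enlarge the
adapted cover $X'$ so that the sum of all Jordan--Hölder factors has connected holonomy
group on $X'$.

\subsection{Steps with a non-standard coefficient}

The Lie-theoretic end of the next proof is a form of Kostant's characterisation of
$\fsl$, cf.~\cite[Ch.~1]{Kat}.

\begin{prop}[Holonomy and pseudo-reflections]\label{prop:refl}
Let $E$ be a stable step such that $\Delta_E$ has a non-standard coefficient. Then its
holonomy group $G$ on $X'$ is trivial or $\SL(V)$.
\end{prop}

\begin{proof}
The group $\Gamma$ permutes the isotypic summands of the polystable sheaf $E$. Suppose that
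a generator of an inertia group has a cycle of length $k\ge2$ on them. On the sum of these
$k$ summands, its spectrum is invariant under the $k$-th roots of unity. By
Observation~\ref{obs:inertia}, $k=2$ and the divisor in question has coefficient $\frac12$.
So if $\Gamma_1$ is the stabiliser of one summand, the cover $X'/\Gamma_1\to X$ is
admissible. By Lemma~\ref{lem:cover}(1) there is only one summand. Thus
$V=V_0^{\oplus m}$, with $V_0$ irreducible. The centre of $G$ acts by scalars and $\det E$
is torsion, so $G$ is semisimple and contained in $\SL(V)$.

Take the fibre $V$ at a general point over a component with non-standard coefficient. The
inertia group provides a pseudo-reflection that normalises $G$ and has an eigenvalue
$\zeta\ne\pm1$. Let $V=L\oplus H$ be its eigenspace decomposition, with $\dim L=1$. The
numbers $\zeta^{-1},1,\zeta$ are distinct, so the Lie algebra of $G$ decomposes as
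$\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$. Here $\fg_1\subseteq\Hom(L,H)$,
$\fg_{-1}\subseteq\Hom(H,L)$, and $\fg_0$ preserves $L$ and $H$.

The subspace $L+\fg_1L$ is a submodule. If $\fg_1=0$, then $\dim V_0=1$ and $G$ is trivial.
Otherwise $\fg$ contains an endomorphism of rank one, so $m=1$. Irreducibility then gives
$\fg_1=\Hom(L,H)$ and, dually, $\fg_{-1}=\Hom(H,L)$. These two spaces generate $\fsl(V)$.
\end{proof}

The comparison of canonical classes in the next proof is in the spirit of \cite{LPT}.

\begin{prop}[Algebraicity of steps with boundary]\label{prop:RC}
Let $\sF\subset\sF'$ be a stable step with $\Delta_E\ne0$, where $\sF$ is induced by a
fibration $X\dashrightarrow Y$. Then $\sF'$ is induced by a fibration
$X\dashrightarrow Y\dashrightarrow Z$, and the general fibre of $Y\dashrightarrow Z$ is
rationally connected.
\end{prop}

\begin{proof}
Consider the fibrations $Y\dashrightarrow Z$ with rationally connected fibres such that the
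foliation $\sA$ induced by $g:X\dashrightarrow Z$ is contained in $\sF'$. The identity is
one of them. Choose one with $\dim Z$ minimal, and a model $Z$ such that no divisor of $X$
maps to a set of codimension two. The foliation $\sF'$ is the preimage of a foliation $\sH$
on $Z$.

We claim that $K_\sH$ is pseudoeffective. If not, the maximal destabilising subsheaf of $\sH$
has positive slope for some movable class, and is a foliation for slope reasons. It has
rationally connected leaves by Theorem~\ref{thm:Ou}. Together with \cite{GHS}, this
contradicts minimality.

The injection $\sF'/\sA\to g^*\sH$ now gives $\deg(K_{\sF'}-K_\sA)\ge0$. In the equation
$$
0=\deg(K_\sA+\Delta_\sA)+\deg(K_{\sF'}-K_\sA)+\deg(\Delta_{\sF'}-\Delta_\sA)
$$
all three terms are therefore non-negative. So $\sA$ is critical and
$\Delta_\sA=\Delta_{\sF'}\ne\Delta_\sF$. Stability of the step gives $\sA=\sF'$.
\end{proof}

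\subsection{Trivial steps}

\begin{prop}[Algebraicity of the trivial part]\label{prop:trivial}
Let $\sF$ be critical and induced by a fibration, and let $\fa=H^0(X',T/F)^\Gamma$. Let $\sF'$
be the critical subsheaf with $F'/F=\fa\otimes\sO$. Then $\sF'$ is induced by a fibration.
\end{prop}

Here $\fa\otimes\sO\to T/F$ is injective with saturated image, because $T/F$ is semistable of
degree zero.

\begin{proof}
We may assume that $n\ge2$, and use the notation of Lemma~\ref{lem:base}.

\emph{Step 1: Vector fields on the base.} A non-zero $v\in\fa$ defines a step of rank one, and
$\iota_v\eta_\sF$ is a constant multiple of the form of the corresponding critical subsheaf. It
is therefore closed. So $v$ descends to a meromorphic vector field on $Y$ that preserves $\eta$.
By Lemma~\ref{lem:base}(1), $\fa$ is then exactly the space of meromorphic vector fields on $Y$
that are holomorphic on $Y^\circ$ and tangent to $B$.

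\emph{Step 2: The flows are meromorphic.} Cover $X$ by finitely many connected open sets $U_i$
with finite maps $p_i:U_i\to\mathbb D^n$ onto a polydisc. Since $X\setminus X^\circ$ has
codimension at least two, we can arrange that $p_i^{-1}(H)$ is relatively compact in $X^\circ$,
where $H=\{\max(|z_1|,|z_2|)>\frac12\}\subset\mathbb D^n$. Let $K=\bigcup p_i^{-1}(H)$. The
envelope of holomorphy of $H$ is $\mathbb D^n$, so every divisor of $X$ meets $K$.

For a small ball $\bB\subset\fa$, the flow $\phi_v=\exp(v)$ is defined on $f(K)$ for all
$v\in\bB$. Let $d_i$ be the degree of $p_i$, and consider the holomorphic map
$$
\bB\times H\to\operatorname{Sym}^{d_i}(X\times Y),\qquad
(v,z)\mapsto\sum_{p_i(x)=z}\bigl(x,\phi_v(f(x))\bigr).
$$
A meromorphic map from a domain in a Stein manifold to a compact Kähler manifold extends
meromorphically to the envelope of holomorphy \cite{Iva}. Applying this to a resolution of the
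symmetric power, we extend the map to $\bB\times\mathbb D^n$. So $(v,x)\mapsto\phi_v(f(x))$
extends meromorphically to $\bB\times U_i$.

These extensions agree with the flow near $\{0\}\times X^\circ$, so they glue. The result is
constant along the fibres of $f$. We obtain a meromorphic family $\bB\times Y\dashrightarrow Y$ of
bimeromorphic maps $\phi_v$. They preserve a single-valued power $\eta^m$.

\emph{Step 3: The Zariski closure of the family.} For $v$ in a dense Zariski-open subset of $\bB$,
the graphs of the $\phi_v$ form an analytic family of cycles in $Y\times Y$. Let $Z$ be its Zariski
closure in the cycle space. It is irreducible, and compact by \cite{Fjk}. There is a dense
Zariski-open subset $Z^\circ\subseteq Z_{\mathrm{reg}}$ whose points $z$ have the following
properties.
\begin{itemize}
\item The cycle $z$ is the graph of a bimeromorphic map $\phi_z$ that preserves $\eta^m$.
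\item The map $Z\times Y\dashrightarrow Y$ is holomorphic along a big open subset of $\{z\}\times Y$.
\item Differentiating $z'\mapsto\phi_z^{-1}\circ\phi_{z'}$ at $z$ embeds the tangent space of $Z$
into the space of meromorphic vector fields on $Y$.
\end{itemize}
Choose $v\in\bB$ whose graph $z$ lies in $Z^\circ$, and let $w$ be one of these vector fields. Every
prime divisor $P$ of $Y$ that meets $Y^\circ$ meets the open set $f(K)$, on which $\phi_v$ is
biholomorphic. So $w$ is holomorphic at a general point of $P$. It preserves $\eta^m$, so it is
tangent to $B$. By Step~1, $w\in\fa$. Hence $\dim Z\le\dim\fa$.

The union of the cycles in $Z$ is thus an analytic subset of $Y\times Y$ of dimension at most
$\dim Y+\dim\fa$. Its general fibre over $Y$ contains a local leaf of the foliation generated by
$\fa$, and has the same dimension. So the general leaf is open in its Zariski closure. Passing to the
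cycle space of $Y$, these closures define the required fibration.
\end{proof}

\subsection{The remaining steps}

In this subsection $\sF\subset\sF'$ is a stable step of rank at least two with $\Delta_E$ reduced, and
$\sF$ is induced by a fibration. By Lemma~\ref{lem:cover}, $G=\Hol(E)$ is a connected irreducible
subgroup of $\SL(V)$. We write $E=f^*\sE$ as in Lemma~\ref{lem:base}. As a pull-back, $E$ has a flat
connection $\nabla^\sF$ along $\sF$, and this connection preserves the trivialisation of $\det E$. We
assume in addition:
\begin{equation}\label{eq:hyp}
\begin{gathered}
\text{every Jordan--Hölder factor of $F$ has trivial,}\\
\text{special linear or symplectic holonomy group on $X'$.}
\end{gathered}
\end{equation}

\begin{lem}[Descent of the holonomy]\label{lem:descent}
We have $\Hom(F,\gamma^*\fsl(E))=0$. The $G$-structure of $E$ descends to a $G$-structure of $\sE$ that
is defined by meromorphic tensors on $Y$.
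\end{lem}

\begin{proof}
By Schur's lemma, $\fsl(V)$ has no invariant vectors, and the centre of $G$ acts trivially on it. So
the holonomy group of each stable summand of $\gamma^*\fsl(E)$ is a non-trivial quotient of an adjoint
group, and has trivial centre. The groups $\SL(r)$ and $\Sp(r)$ have non-trivial centre for $r\ge2$. By
\eqref{eq:hyp}, the semistable sheaves $F$ and $\gamma^*\fsl(E)$ have no common Jordan--Hölder factor.
This gives the first claim.

The failure of $\nabla^\sF$ to preserve the $G$-structure is a morphism from $\sF$ to the summand of
$\fsl(E)$ that corresponds to $\fsl(V)/\fg$. It vanishes on $F\subseteq\gamma^*\sF$, so it is zero. The
tensors that define $G$ are thus constant along the fibres of $f$, and descend to meromorphic tensors on
$Y$. They are holomorphic and of constant type on $Y^\circ$, because $X^\circ\to Y^\circ$ is surjective
and equidimensional.
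\end{proof}

We need a logarithmic refinement of Theorem~\ref{thm:Ou} in rank one.

\begin{lem}[Foliations by affine lines]\label{lem:A1}
Let $D$ be an snc divisor on a compact Kähler manifold $N$, and $\sG\subseteq\sT_N(-\log D)$ a saturated
subsheaf of rank one. If $\sG^*$ is not pseudoeffective, then the closure of a general leaf is a rational
curve whose normalisation has at most one point over $D$.
\end{lem}

\begin{proof}
The saturation of $\sG$ in $\sT_N$ has positive degree for some movable class, so the leaves are rational
curves. Call the points over $D$ punctures, and suppose that there are at least two. For each ordered pair
$(p,p')$ of distinct punctures, take the form $dt/t$ on the leaf, where $\dv t=p-p'$. After a generically
finite base change of the family of leaves, each $t$ can be chosen as a meromorphic function on the total
space, locally over the base. The product of all these forms is therefore a non-zero meromorphic section of
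a positive power of $\sG^*$.

Let $Q\subset N$ be a prime divisor and $\xi$ a local generator of $\sG$. If $\xi$ is tangent to $Q$, it
lifts to every finite cover as a vector field tangent to the preimage of $Q$. So $\xi(t)/t$ has no pole
there. If $\xi$ is not tangent to $Q$, then $Q\not\subseteq D$, and a general point of $Q$ lies on a general
leaf and is not a puncture. Again $\xi(t)/t$ has no pole. So the section is holomorphic, a contradiction.
\end{proof}

\begin{prop}[Non-existence of connections]\label{prop:noconn}
Let $p:M_Y\to Y^\circ$ be the bundle of closed $G$-orbits in the space of lines of $\sE$. There is no
holomorphic partial connection $\sE\to\sE^*\otimes\sE$, meromorphic on $Y$, that preserves $M_Y$.
\end{prop}

\begin{proof}
Such a connection gives a horizontal lift $p^*\sE\to\sT_{M_Y}(-\log p^{-1}\lceil B\rceil)$. Its restriction to
the tautological bundle $\sO(-1)$ is a line subbundle, namely the geodesic foliation. All data are meromorphic
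on $Y$. So there is a compact Kähler manifold $N\supseteq M_Y$ with an snc divisor $D$ such that
$N\setminus D=p^{-1}(Y^\circ\setminus\lceil B\rceil)$, and the line subbundle extends to a saturated subsheaf
$\sG\subseteq\sT_N(-\log D)$.

If $\sG^*$ were pseudoeffective, pulling back its metric would give a gauge for $E$, contradicting
Corollary~\ref{cor:nogauge}. By Lemma~\ref{lem:A1}, the general geodesic therefore contains an affine line in
$N\setminus D$. These lines are not contracted by $p$, and their images sweep out an open subset of
$Y^\circ\setminus\lceil B\rceil$, where $\eta$ is holomorphic. This contradicts Lemma~\ref{lem:noA1}.
\end{proof}

\begin{prop}[Holonomy and algebraicity]\label{prop:SLSp}
The group $G$ is $\SL(V)$ or $\Sp(V)$, and $\sF'$ is induced by a fibration.
\end{prop}

\begin{proof}
The first prolongation $\fg^{(1)}$ is the kernel of the skew-symmetrisation map
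$\delta:V^*\otimes\fg\to\bigwedge^2V^*\otimes V$. By the classification of Cartan and Kobayashi--Nagano
\cite{KN}, see also \cite{Bry}, the only irreducible subalgebras of $\fsl(V)$ with $\fg^{(1)}\ne0$ are $\fsl(V)$
and $\mathfrak{sp}(V)$.

Suppose that $\fg^{(1)}=0$, and choose a $G$-invariant complement $C$ to the image of $\delta$. Locally on
$Y^\circ$, the $G$-connections on $\sE$ along $\sE$ form an affine space under $\sE^*\otimes\fg$. Since $\sE$ is
involutive, the torsion $\nabla_ab-\nabla_ba-[a,b]$ is a section of $\bigwedge^2\sE^*\otimes\sE$. When the
connection is changed by $A$, the torsion changes by $\delta(A)$. So exactly one local $G$-connection has torsion
in $C$. These connections glue. The result is meromorphic on $Y$, because it is the unique solution of linear
equations with meromorphic coefficients. This contradicts Proposition~\ref{prop:noconn}, and proves the first
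claim.

It follows that $\widehat M$ consists of all non-zero vectors. Let $\sH\supseteq\sE$ be the foliation on $Y$ whose
preimage is $\sF'$. If $\sH$ is not induced by a fibration, Theorem~\ref{thm:Ou}(2) gives a log-homogeneous
plurisubharmonic function of moderate growth on the total space of $\sH$, over a big open set. Composing it with
$E\to\sE\to\sH$ gives a gauge. This contradicts Corollary~\ref{cor:nogauge}.
\end{proof}

\subsection{End of the proof}

\subsubsection*{Step 1 in the proof of Theorem~\ref{thm:main}: Construction of the tower}

Start with $\sF_0=0$. Suppose that $\sF_{j-1}\ne\sT_X$ is critical, is induced by a fibration, and satisfies
\eqref{eq:hyp}. If $T/F_{j-1}$ has a non-zero $\Gamma$-invariant section, define $\sF_j$ by
Proposition~\ref{prop:trivial}. This is case (a).

Otherwise choose any stable step $\sF_{j-1}\subset\sF_j$. If $\Delta_j$ has a non-standard coefficient,
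Propositions~\ref{prop:refl} and \ref{prop:RC} give case (c). If not, $E_j$ is a sheaf on $X$ with trivial
determinant, by Lemma~\ref{lem:cover}. It has no sections, so its rank is at least two, and
Proposition~\ref{prop:SLSp} gives case (b).

In every case $\sF_j$ is induced by a fibration and satisfies \eqref{eq:hyp}, so we can continue until we reach
$\sT_X$. Assertion (1) follows from Proposition~\ref{prop:form}. Strong stability follows from
Lemma~\ref{lem:cover}(1), since being critical does not depend on the Kähler class.

\subsubsection*{Step 2 in the proof of Theorem~\ref{thm:main}: Independence of the factors}

The holonomy algebra of $\bigoplus E_j$ on $X'$ lies in a product of simple Lie algebras, and surjects onto each
factor. If it is not the whole product, then by the Goursat--Ribet lemma its projection to some pair of factors,
with indices $i<j$, is the graph of an isomorphism. Such an isomorphism carries the standard representation to the
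standard representation or its dual. So on $X'$ there is an isomorphism $\Phi$ from $E_i$ to $E_j$ or $E_j^*$. It is
unique up to a scalar, hence equivariant up to a character of $\Gamma$.

Suppose that one of the two steps is of type (c). Then some inertia element acts on one fibre as a non-trivial
pseudo-reflection, and on the other as the identity. The pseudo-reflection would be a scalar, which is impossible in
rank at least two.

So both steps are of type (b), and $\Phi$ is defined on $X$ by Lemma~\ref{lem:cover}(3). We compare the connections
along $\sF_{i-1}$ that the two sheaves carry as pull-backs. Their difference is a morphism $\sF_{i-1}\to\fsl(E_i)$,
which vanishes by Lemma~\ref{lem:descent}. Hence $\Phi$ descends to $Y_{i-1}$. There it identifies the bundle $\sE_i$
of Lemma~\ref{lem:base} meromorphically with a pull-back from $Y_{j-1}$.

Since $\sF_i\subseteq\sF_{j-1}$, this gives a meromorphic connection on $\sE_i$ along $\sE_i$. Its pull-back to
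$X^\circ$ is induced by the holomorphic connection $\nabla^{\sF_{j-1}}$ of $E_j$. In the coordinates of
Lemma~\ref{lem:base}, local sections of $\sE_i$ lift to local sections of $\sF_i$. So the connection is holomorphic on
$Y_{i-1}^\circ$. It preserves the bundle of closed orbits, which here consists of all lines. This contradicts
Proposition~\ref{prop:noconn}, and proves (3). \qed

\begin{proof}[Proof of Corollary~\ref{cor:socle}]
The socle filtration is compatible with covers, and is $\Gamma$-invariant. By averaging, a $\Gamma$-sheaf of degree zero
is polystable exactly if it is a direct sum of stable $\Gamma$-sheaves. So each term of the filtration is the saturated
sum of the stable steps that start at the previous term. By Proposition~\ref{prop:form}, this description does not
involve the Kähler class.

Whether a foliation is induced by a fibration can be checked on a cover, so we may assume that Lemma~\ref{lem:cover}
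holds. The socle of $T/F$ is the direct sum of $\fa\otimes\sO$ and of non-trivial stable steps. Adjoin $\fa\otimes\sO$
by Proposition~\ref{prop:trivial}, and then the other summands one at a time, by Propositions~\ref{prop:RC} and
\ref{prop:SLSp}. Condition \eqref{eq:hyp} holds throughout, by Theorem~\ref{thm:main} and the uniqueness of
Jordan--Hölder factors. Induction along the filtration finishes the proof.
\end{proof}

\section{Limits of the structure theory}\label{sec:limits}

The failure of polystability is known from \cite{BFPT,CG,Gue}. Here is an example without boundary that can be checked by
hand.

\begin{ex}[The filtration need not split]
The surface $X=\{w^2=x^3z^3-y^6\}\subset\bP(1,1,1,3)$ has trivial canonical sheaf. Its singularities are two simple
elliptic points, so it is log canonical. The vector field $x\partial_x-z\partial_z$ vanishes at the two smooth points with
$x=z=0$, and so does its lift to any quasi-étale cover at the points above them. By the Bochner principle, no such cover
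has polystable tangent sheaf. The tower of Theorem~\ref{thm:main} has two steps of type (a). The map
$(u,v)=(xz/y^2,w/y^3)$ is a fibration over the elliptic curve $v^2=u^3-1$, whose fibres are the closures of the
$\bC^*$-orbits.
\end{ex}

\begin{ex}[Log canonicity is needed]
The cone in $\bP^3$ over a smooth plane quartic is normal and has trivial canonical sheaf. Its ruling defines a subsheaf
$\sO_X(1)\subset\sT_X$. So $\sT_X$ is not semistable on any quasi-étale cover, and has no filtration as in
Theorem~\ref{thm:main}.
\end{ex}

\begin{ex}[Case (c) occurs]
Let $X=\bP^1$, and let $\Delta$ consist of five points with coefficient $\frac25$. This Calabi--Yau pair has no non-trivial
admissible cover. Its tangent sheaf is a single step of type (c), with trivial restricted holonomy group.
\end{ex}

Theorem~\ref{thm:main} determines the graded pieces of $T$ and integrates the filtration. It does not determine the
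extension classes between the pieces, and we make no claim about which extensions occur.

\end{document}
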